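# EULER-SCALE FLUCTUATIONS OF THE CONSERVATION LAWS OF THE QUANTUM NON-LINEAR SCHRÖDINGER EQUATION

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the formula of generalised hydrodynamics for the space-time correlations of the repulsive Lieb–Liniger gas, at every coupling, density and positive temperature, and in generalised Gibbs ensembles. The density fluctuations converge to a Gaussian field under all the commuting flows. This gives the predicted current fluctuations and, after fluid-cell averaging, the correlations of the higher conserved densities and the Drude weights. The hydrodynamic length $\ell$ and the ring length $L$ are assumed to satisfy $\sqrt L\log^2L\ll\ell\ll L$. The main estimate holds in every Bethe state: at long wavelength the density creates just one particle–hole pair.

## I. INTRODUCTION

Generalised hydrodynamics was proposed ten years ago as the large-scale theory of integrable systems [1,2]. One of its sharpest predictions, due to Doyon and Spohn [3], is an explicit formula for the equilibrium space-time correlations of all conserved densities, and hence for the Drude weights. De Nardis and Panfil [4] obtained the formula for the particle density by retaining only single particle–hole pairs, and it has been checked at strong coupling [5]. Proofs exist for classical systems, notably hard rods [6] and the Toda lattice [7]. For quantum spin chains, Doyon [8] derived linearised Euler equations on an abstract space of charges, without determining that space or the velocities. The obstacles to a microscopic derivation in the Bose gas are discussed in ref. [9]. We know of no proof of the formula for the interacting Lieb–Liniger gas, and the object of this paper is to give one.

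We first fix the notation [10]. There are $N$ bosons on a ring of length $L$, with
$$H=-\sum_j\partial_j^2+2c\sum_{j<k}\delta(x_j-x_k),\qquad c>0. \tag{1.1}$$
Put $\phi(x)=2\arctan(x/c)$ and $K=\phi'$. For distinct $I_1,\dots,I_N\in\mathbb Z+(N-1)/2$ the Bethe equations
$$Z(\lambda_j)=2\pi I_j,\qquad Z(z)=Lz+\sum_k\phi(z-\lambda_k), \tag{1.2}$$
have a unique real solution [11]. On $0<x_1<\dots<x_N<L$ the wave function is
$$\chi_\lambda=\sum_{\pi\in S_N}(-1)^\pi\exp\Big[i\sum_j\lambda_{\pi j}x_j+\frac i2\sum_{j>k}\phi(\lambda_{\pi j}-\lambda_{\pi k})\Big]. \tag{1.3}$$
The states $\psi_I=\chi_\lambda/\|\chi_\lambda\|$ form an orthonormal basis [12]. They are antisymmetric in the $I_j$, and we set $\psi_I=0$ if two of these coincide. Each real polynomial $f$ defines a conserved operator $Q_f$ with eigenvalues $Q_f(I)=\sum_jf(\lambda_j)$. The momentum $P$ and the energy $H$ correspond to $f=\lambda$ and $f=\lambda^2$.

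Davies and Korepin [13] found that the higher $Q_f$ have no usable normal ordered densities. The charges can nevertheless be built from operators $J_r$ which are of first order in each variable, or read off from the eigenvalue of the transfer matrix. In section II we express every conserved density and current through commutators of the charges with the single operator
$$n_m=\sum_je^{ik_mx_j},\qquad k_m=2\pi m/L .$$

It then remains to find the action of $n_m$ on Bethe states. Let $I+me_a$ denote $I$ with $I_a$ increased by $m$, and define
$$B_m\psi_I=\sum_ad_a\,\psi_{I+me_a},\qquad d_a=Z'(\lambda_a)/L. \tag{1.4}$$
Our first result, proved in sections III and IV, is that **for every Bethe state with $N\le\varrho L$, and $L$ large,**
$$\sum_{m\ne0}\frac{\|(n_m-B_m)\psi_I\|^2}{m^2}\le C\sqrt L\,\log^2L , \tag{1.5}$$
**where $C$ depends only on $c$ and $\varrho$.** For comparison, $\|B_m\psi_I\|^2$ is of order $L$ at positive temperature.

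Now let $w$ be a non-constant real polynomial which is bounded below, and let $\langle\cdot\rangle$ be the expectation in the $N$-particle state $\omega=e^{-Q_w}/\operatorname{tr}e^{-Q_w}$. The Gibbs state is $w=\beta\lambda^2$. Let $N/L\to\varrho_0>0$. In section V we recover the Yang–Yang description [11,14] of this state:
$$\varepsilon=w-\alpha-\frac1{2\pi}K*\log(1+e^{-\varepsilon}),\quad \vartheta=\frac1{1+e^\varepsilon},\quad 2\pi\rho=\vartheta d,\quad d=1+K*\rho, \tag{1.6}$$
with the constant $\alpha$ fixed by $\int\rho=\varrho_0$. The velocity $v^f$ of the flow $Q_f$ is defined by
$$d\,v^f=f'+K*(\rho v^f). \tag{1.7}$$
The usual effective velocity is $v=v^{\lambda^2}$, and the dressing of $h=f'$ is $h^{\rm dr}=d\,v^f$.

The hydrodynamic length $\ell$ will satisfy
$$\ell/L\to0,\qquad \ell\big/\big(\sqrt L\log^2L\big)\to\infty . \tag{1.8}$$
Let $g$ be a real function of bounded variation, constant near $+\infty$ and near $-\infty$, and put $\hat g(\kappa)=(i\kappa)^{-1}\int e^{-i\kappa x}dg(x)$. Define the bounded self-adjoint operator
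$$\Phi(g,f)=\frac{\sqrt\ell}L\sum_{m\ne0}\hat g(\ell k_m)\,e^{i\ell Q_f}n_me^{-i\ell Q_f}. \tag{1.9}$$
For compactly supported $g$ this is the fluctuation of $\ell^{-1/2}\sum_jg(x_j/\ell)$, evolved for time $\ell$ by $Q_f$. A *field* is a finite sum $\Phi=\sum_i\Phi(g_i,f_i)$ in which $\sum_ig_i$ has compact support. Its *symbol* is
$$a(x,\lambda)=d(\lambda)\sum_ig_i\big(x+v^{f_i}(\lambda)\big).$$
Our main result, proved in section VI, is that **for any fields $\Phi_1,\dots,\Phi_r$ with symbols $a_1,\dots,a_r$, in the limit (1.8),**
$$\langle\Phi_i\Phi_j\rangle\to\mathcal C_{ij}=\iint\rho(1-\vartheta)\,a_ia_j\,dx\,d\lambda, \tag{1.10}$$
$$\langle e^{i\Phi_1}\cdots e^{i\Phi_r}\rangle\to\exp\Big(-\frac12\sum_{i,j}\mathcal C_{ij}\Big). \tag{1.11}$$
Thus the fluctuations become a classical Gaussian field, which is transported with the velocities (1.7).

In particular the density correlation under $H$ is
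$$\langle\Phi(g_1,t\lambda^2)\Phi(g_2,0)\rangle\to\iint\rho(1-\vartheta)\,d^2\,g_1(x+tv)\,g_2(x)\,dx\,d\lambda , \tag{1.12}$$
which is the prediction of refs. [3,4]. The corresponding formulae for currents and higher densities are (2.3)–(2.5).

## II. CONSERVED DENSITIES AND LOCAL BOOSTS

The operator $J_r$ of ref. [13], written out there for $r\le4$, has as its eigenvalue $i^r$ times the $r$-th elementary symmetric function of the $\lambda_j$. It consists of products of distinct $\partial_j$ and of contact terms. Conjugation by $\exp(i\sum g(x_j))$ therefore replaces $p_j=-i\partial_j$ by $p_j+g'(x_j)$ and changes nothing else. This is a boost with a position-dependent momentum. For $g=\epsilon x$ it is an ordinary boost:
$$e^{i\epsilon X}\chi_\lambda=\chi_{\lambda+\epsilon},\qquad X=\sum_jx_j ,\quad 0<x_j<L, \tag{2.1}$$
where $\epsilon$ is added to every rapidity. To first order the boost changes $Q_f$ by $\epsilon Q_{f'}$.

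Accordingly we take the density of $Q_h$, where $h=f'$, to be the response of $Q_f$ to a local boost. For $m\ne0$ its Fourier modes, and those of its current, are the following forms on Bethe states:
$$q_{h,m}=k_m^{-1}[Q_f,n_m],\qquad j_{h,m}=k_m^{-1}[H,q_{h,m}]. \tag{2.2}$$
For $h=1$ and $h=\lambda$ we get the particle and momentum densities. For $h=\lambda^2$ the explicit $H_3$ of ref. [13] gives the energy density, up to a total derivative.

The higher forms need not be operators, but averaging along the flow makes them so. Let $g$ be smooth with compact support, and let $\mathcal G'=g$. The field
$$\Phi_h(g,t)=\tau^{-1}\big[\Phi(\mathcal G,t\lambda^2+\tau f)-\Phi(\mathcal G,t\lambda^2)\big]$$
is the fluctuation of $q_h$ at time $\ell t$, tested against $g$ and averaged along the flow $Q_f$ for time $\ell\tau$. As $\tau\to0$ its symbol tends to $h^{\rm dr}g(x+tv)$ in $L^2(\rho\,dx\,d\lambda)$, by dominated convergence. So (1.10) implies
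$$\lim_{\tau\to0}\lim_{L\to\infty}\langle\Phi_{h_1}(g_1,t)\Phi_{h_2}(g_2,0)\rangle=\iint\rho(1-\vartheta)\,h_1^{\rm dr}h_2^{\rm dr}\,g_1(x+tv)\,g_2(x)\,dx\,d\lambda . \tag{2.3}$$

Similarly $\tau^{-1}[\Phi_h(g,\tau)-\Phi_h(g,0)]$ is the averaged current $j_h$, tested against $g'$. Its symbol tends to $v\,h^{\rm dr}g'$. In the same double limit, the covariance of two such currents is $\int g'^2dx$ times the Drude matrix
$$\int\rho(1-\vartheta)\,v^2\,h_1^{\rm dr}h_2^{\rm dr}\,d\lambda . \tag{2.4}$$

No averaging is needed for the number $\mathcal J_T=(2TP+X-e^{iTH}Xe^{-iTH})/L$ of particles which cross the origin in time $T$. Take $T=\ell$, and let $g$ be the unit step function. Then $T^{-1/2}(\mathcal J_T-2TP/L)=\Phi(g,\lambda^2)-\Phi(g,0)$. By (1.10) and (1.11) this is asymptotically Gaussian, with variance
$$\int\rho(1-\vartheta)\,d^2\,|v|\,d\lambda . \tag{2.5}$$
In the Gibbs state the subtraction of $2TP/L$ is immaterial. Indeed, raising every $I_j$ by one preserves $H-P^2/N$ and raises $P$ by $2\pi N/L$, so that $\langle P^2\rangle=O(L)$. Formulae (2.3)–(2.5) are those of ref. [3].

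The boost (2.1) also gives access to $n_m$, through Slavnov's formula [15,16]. In the normalisation (1.3) that formula reads as follows. If $\lambda$ solves (1.2) and $\mu\in\mathbb R^N$ is arbitrary, then
$$\langle\chi_\lambda,\chi_\mu\rangle=e^{iL\sum_k(\mu_k-\lambda_k)/2}\,W\det M, \tag{2.6}$$
$$M_{jk}=\frac{2\sin\zeta_k}{\mu_k-\lambda_j}-S(\mu_k-\lambda_j,\zeta_k),\qquad 2\zeta_k=Z(\mu_k)-2\pi I_k,\qquad S(x,\zeta)=\frac{2x\sin\zeta+2c\cos\zeta}{x^2+c^2},$$
$$\log W=\sum_{j,k}\Lambda(\mu_k-\lambda_j)-\sum_{j<k}\big[\Lambda(\lambda_j-\lambda_k)+\Lambda(\mu_j-\mu_k)\big],\qquad \Lambda(x)=\tfrac12\log(1+x^2/c^2).$$
Here $Z$ is formed from $\lambda$, and the poles of $M_{jk}$ are removable. Up to column factors, $M_{jk}$ is the $\lambda_j$-derivative of the transfer matrix eigenvalue at $\mu_k$.

The function $S$ is bounded together with all its derivatives, and $S(x,0)=K(x)$. Since $\log W=\frac12\sum_{j,k}\int_{\lambda_j}^{\mu_j}\int_{\lambda_k}^{\mu_k}\Lambda''(y-x)\,dy\,dx$, we have
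$$|\log W|\le C\Big(\sum_j|\mu_j-\lambda_j|\Big)^2 . \tag{2.7}$$
At $\mu=\lambda$, eq. (2.6) is the Gaudin–Korepin norm formula [17]:
$$\|\chi_\lambda\|^2=\det G,\qquad G=D-\mathsf K,\qquad D=\operatorname{diag}(D_j),\quad D_j=Z'(\lambda_j),\quad \mathsf K_{jk}=K(\lambda_j-\lambda_k).$$

## III. ONE PARTICLE–HOLE SECTOR

In this section and the next, constants depend only on $c$ and $\varrho$. We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_2$ for the Hilbert–Schmidt norm.

We have $L\le Z'\le CL$ and $|Z''|,|Z'''|\le CL$. Hence $|\lambda_j-\lambda_k|$ is comparable with $|I_j-I_k|/L$. The matrix $G-L$ is a graph Laplacian, so $G\ge L$. The Neumann series shows that $G^{-1}$ has non-negative entries, and its row sums are $1/L$. Writing $R=G^{-1}\mathsf KD^{-1}$, we obtain
$$\|G^{-1}\|\le1/L,\qquad G^{-1}=D^{-1}+R,\qquad 0\le R_{jk}\le C/L^2,\qquad\|R\|_2\le C/L. \tag{3.1}$$
Say that a matrix $\Gamma$ has *size* $b$ if $|\Gamma_{jk}|\le Cb\,[(1+|I_j-I_k|)^{-1}+L^{-1}]$. Summing over rows and columns gives
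$$\|\Gamma\|\le Cb\log L,\qquad\|\Gamma\|_2\le Cb\sqrt L . \tag{3.2}$$

Equations (1.2) have a unique solution for any real $I$, because they are the stationarity conditions of a convex function with Hessian $G$. Moreover $\partial\lambda/\partial I=2\pi G^{-1}$, and (3.1) remains valid.

Let us increase $I_a$ at unit speed. By (3.1), $\dot\lambda_a=2\pi/D_a+O(L^{-2})$, and $\dot\lambda_k=O(L^{-2})$ for $k\ne a$. The entry $\dot G_{aa}$ and the derivative $\dot D_a$ are therefore $O(1)$. The other entries of $\dot G$ on the diagonal, and in row and column $a$, are $O(1/L)$. All remaining entries are $O(L^{-2})$. It follows that $\operatorname{tr}G^{-1}\dot G=O(1/L)$. So the rapidities $\mu$ of $J=I+me_a$, for $|m|\ge1$, satisfy
$$\mu_k-\lambda_k=O\Big(\frac{|m|}{L^2}\Big)\ \ (k\ne a),\qquad \mu_a-\lambda_a=\frac{2\pi m}{D_a}+O\Big(\frac{m^2}{L^2}\Big),\qquad\frac{\|\chi_\mu\|}{\|\chi_\lambda\|}=e^{O(|m|/L)} . \tag{3.3}$$

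Suppose now that $m$ is an integer, that $1\le|m|\le\sqrt L$, and that the site $I_a+m$ is vacant. We shall prove
$$\langle\psi_J,n_m\psi_I\rangle=d_a+O\big(|m|\log L/\sqrt L\big). \tag{3.4}$$
As in ref. [18], we obtain the form factor by differentiating a scalar product. The Fourier series of $X$ is
$$X=\frac{NL}2+\sum_{m\ne0}\frac i{k_m}\,n_m , \tag{3.5}$$
and $n_m$ raises the momentum by $k_m$. Apply (2.6) to $\chi_{\mu+\epsilon}$. The determinant vanishes at $\epsilon=0$, by orthogonality. The phase factor is then $(-1)^m$, and we absorb it into column $a$ by redefining $2\zeta_k=Z(\mu_k+\epsilon)-2\pi J_k$. Using (2.1),
$$\langle\chi_\lambda,n_{-m}\chi_\mu\rangle=k_m\,W\,\partial_\epsilon\det M\big|_{\epsilon=0}. \tag{3.6}$$

All quantities below are evaluated at $\epsilon=0$. The Bethe equations for $\mu$, together with (3.3), give
$$2\zeta_k=\sum_l\big[\phi(\mu_k-\lambda_l)-\phi(\mu_k-\mu_l)\big]=O(|m|/L),\qquad\partial_\epsilon\zeta_k=\tfrac12Z'(\mu_k).$$
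Since $Z(\mu_k)-Z(\lambda_j)=2\pi(J_k-I_j)+2\zeta_k$, we have $|\mu_k-\lambda_j|\ge|J_k-I_j|/CL$.

Let $u$ be column $a$ of $M$. Let $\tilde M$ be the matrix obtained from $M$ on replacing that column by column $a$ of $G$, and put $E=\tilde M-G$. For $j\ne k\ne a$ the estimates just made give
$$E_{jk}=O\Big(\frac{|m|}{|I_j-I_k|}+\frac{|m|}L\Big),\qquad \partial_\epsilon\tilde M_{jk}=O\Big(\frac{L^2}{|I_j-I_k|}+L\Big).$$
For $j=k\ne a$, the first term of $M_{kk}$ is the mean over $[\lambda_k,\mu_k]$ of $Z'(z)\cos\frac12(Z(z)-2\pi I_k)$. Hence $E_{kk}=O(m^2/L)$ and $\partial_\epsilon\tilde M_{kk}=O(L^2)$.

Thus $E$ has size $|m|$, and $\partial_\epsilon\tilde M$ has size $L^2$. From (3.1) and (3.2) we conclude that
$$\|\tilde M^{-1}\|\le2/L,\qquad\|\tilde M^{-1}-G^{-1}\|\le C|m|L^{-2}\log L, \tag{3.7}$$
$$\log\frac{\det\tilde M}{\det G}=\operatorname{tr}D^{-1}E+\operatorname{tr}RE+O\big(\|G^{-1}E\|_2^2\big)=O\big(|m|/\sqrt L\big). \tag{3.8}$$

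The remaining column has entries
$$u_j=O\Big(\frac{|m|}{|J_a-I_j|}+1\Big),\qquad\partial_\epsilon u_j=\frac{Z'(\mu_a)\cos\zeta_a}{\mu_a-\lambda_j}-\frac{2\sin\zeta_a}{(\mu_a-\lambda_j)^2}+O(L).$$
Therefore $\|u\|\le C\sqrt L$ and $\|\partial_\epsilon u\|\le CL^2$, while (3.3) gives $\partial_\epsilon u_a=D_a^2/2\pi m+O(L)$.

By Cramer's rule $\det M=\det\tilde M\,(\tilde M^{-1}u)_a$, and the last factor vanishes at $\epsilon=0$. So
$$\frac{\partial_\epsilon\det M}{\det\tilde M}=(\tilde M^{-1}\partial_\epsilon u)_a-\big(\tilde M^{-1}(\partial_\epsilon\tilde M)\tilde M^{-1}u\big)_a .$$
The second term is $O(\sqrt L\log L)$. In the first we may replace $\tilde M^{-1}$ by $G^{-1}$, at a cost $O(|m|\log L)$. We may then replace $G^{-1}$ by $D^{-1}$, at a cost $O(\sqrt L)$, since a row of $R$ has norm $O(L^{-3/2})$. The result is $D_a/2\pi m+O(\sqrt L\log L)$. Substitute this in (3.6), and use (2.7), (3.3) and (3.8). We obtain (3.4).

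## IV. MANY PARTICLE–HOLE SECTOR

We do not estimate the other form factors individually. We show that the single pairs exhaust a sum rule, so that little weight is left for anything else. Saturation of the $f$-sum rule is a familiar numerical test [19]. Here we use instead the variance of $X$, whose relation to twisted overlaps is known from ref. [20]. Its advantage is that it is a positive sum in every excited state.

The terms of (3.5) map $\psi_I$ to states of different momenta, so
$$\operatorname{Var}X=\sum_{m\ne0}k_m^{-2}\,\|n_m\psi_I\|^2. \tag{4.1}$$
On the other hand, (2.1) and (2.6) with $\mu=\lambda+\epsilon$ give
$$\langle\psi_I,e^{i\epsilon(X-NL/2)}\psi_I\rangle=W\det M/\det G .$$
Let $M_1$ and $M_2$ be the first two derivatives of $M$ at $\epsilon=0$. Taking the second derivative of the logarithm, and using (2.7), we find
$$\operatorname{Var}X=\operatorname{tr}(G^{-1}M_1)^2-\operatorname{tr}G^{-1}M_2+O(L^2). \tag{4.2}$$

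Now $2\zeta_k=Z(\lambda_k+\epsilon)-Z(\lambda_k)$. The first term of $M_{kk}$ is
$$D_k+\tfrac12Z''\epsilon+\big(\tfrac16Z'''-\tfrac1{24}D_k^3\big)\epsilon^2+\cdots .$$
For $j\neq k$ the first term of $M_{jk}$ has first and second derivatives
$$T_{jk}=\frac{D_k}{\lambda_k-\lambda_j},\qquad\frac{Z''(\lambda_k)}{\lambda_k-\lambda_j}-\frac{2D_k}{(\lambda_k-\lambda_j)^2}.$$
Put $T_{kk}=0$. The term $S$ contributes $O(L)$ to each entry of $M_1$, and $O(L^2)$ to each entry of $M_2$.

It follows that $M_2$ has size $L^3$, with diagonal $-D_k^3/12+O(L^2)$. By (3.1) and (3.2),
$$\operatorname{tr}G^{-1}M_2=-\tfrac1{12}\sum_kD_k^2+O(L^{5/2}).$$
It also follows that $T$ has size $L^2$, and that $\|M_1-T\|_2\le CL^2$. Hence $\|D^{-1}T\|_2\le CL^{3/2}$, while
$$\|G^{-1}M_1-D^{-1}T\|_2\le\|R\|_2\|T\|+\|G^{-1}\|\,\|M_1-T\|_2\le CL\log L .$$
Since $\operatorname{tr}(D^{-1}T)^2=-\sum_{j\ne k}(\lambda_j-\lambda_k)^{-2}$, eq. (4.2) becomes
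$$\operatorname{Var}X=\frac1{12}\sum_jD_j^2-\sum_{j\ne k}\frac1{(\lambda_j-\lambda_k)^2}+O(L^{5/2}\log L). \tag{4.3}$$

The quotient $2\pi(I_j-I_k)/(\lambda_j-\lambda_k)$ is a mean value of $Z'$. It is $O(L)$, and it differs from $D_j$ by $O(|I_j-I_k|)$. So we may replace $(\lambda_j-\lambda_k)^{-2}$ by $D_j^2/4\pi^2(I_j-I_k)^2$, with total error $O(L^2\log L)$. Also $\frac1{12}=\sum_{m\ne0}(2\pi m)^{-2}$. The second sum in (4.3) thus removes from the first exactly those $m$ for which $I_j+m$ is occupied. Comparison with (4.1) and (1.4) gives the sum rule
$$\sum_{m\ne0}\frac{\Delta_m}{m^2}=O(\sqrt L\log L),\qquad\Delta_m=\|n_m\psi_I\|^2-\|B_m\psi_I\|^2. \tag{4.4}$$

Put $r_m=\|(n_m-B_m)\psi_I\|^2$, so that
$$r_m=\Delta_m-2\operatorname{Re}\langle B_m\psi_I,(n_m-B_m)\psi_I\rangle .$$
For $|m|\le\sqrt L$, eq. (3.4) gives $r_m\le\Delta_m+C|m|\sqrt L\log L$. For larger $|m|$, the Schwarz inequality gives $\frac12r_m\le\Delta_m+2\|B_m\psi_I\|^2\le\Delta_m+CL$. Divide by $m^2$, sum, and use (4.4). This proves (1.5).

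## V. GENERALISED GIBBS ENSEMBLES

We need the distribution of the quantum numbers under the probabilities $p(I)\propto e^{-Q_w(I)}$. The macroscopic part is known for the Gibbs state [14], but we also need pair statistics. Both follow from moving one particle. Constants may now depend on $w$ and on the fields.

Put $y_j=2\pi I_j/L$ and $\rho_I=L^{-1}\sum_j\delta_{\lambda_j}$. For a positive measure $\sigma$ with finite moments, let $\xi_\sigma=\lambda+\phi*\sigma$ and $d_\sigma=\xi_\sigma'$. Equations (1.2) say that $\xi_{\rho_I}(\lambda_j)=y_j$. In particular $|\lambda_j-y_j|\le\pi\varrho$.

Equation (1.7), with $\sigma$ in place of $\rho$, has a unique solution $v^f_\sigma$ in $L^1(\sigma)$, because $v\mapsto K*(v\sigma)/d_\sigma$ is a strict contraction of $L^1(d_\sigma\sigma)$. The equation itself extends the solution to the whole line. Taking absolute values and integrating gives $\int|v_\sigma^f|d\sigma\le\int|f'|d\sigma$. Hence $K*(v_\sigma^f\sigma)$ and its derivative are bounded by $C\int|f'|d\sigma$.

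Write $\sigma_L\to\sigma$ for weak convergence with every moment bounded. By the Arzelà–Ascoli theorem and uniqueness, this implies $v^f_{\sigma_L}\to v^f_\sigma$ locally uniformly.

For $\sigma=\rho_I$, eq. (1.7) is a linear system with matrix $G/L$, as in ref. [21]. Therefore
$$\partial Q_f/\partial y_a=v^f_{\rho_I}(\lambda_a). \tag{5.1}$$
Suppose that $\rho_I\to\sigma$, and that one particle is moved from $y$ to $y'$ within a bounded interval. By (3.3) the limit $\sigma$ is unchanged along the way. So, uniformly, the change in $Q_f$ is
$$\Delta Q_f=\int_y^{y'}\big[V_\sigma^f(z)+o(1)\big]dz,\qquad V^f_\sigma=v^f_\sigma\circ\xi_\sigma^{-1}. \tag{5.2}$$

We first bound the moments. Let $w_*(y)$ be the minimum of $w$ on $[y-\pi\varrho,y+\pi\varrho]$. A state with consecutive quantum numbers about the origin shows that $\operatorname{tr}e^{-Q_w}\ge e^{-CL}$, whereas
$$\operatorname{tr}e^{-Q_w/2}\le\prod_s\big(1+e^{-w_*(2\pi s/L)/2}\big)\le e^{CL}.$$
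So for a suitable $C_0$ the event $\Omega=\{Q_w\le C_0L\}$ has probability at least $1-e^{-L}$.

Take $I\in\Omega$ with $I_a=s$. There are at least $L$ vacant sites $s'$ with $|s'|\le(\varrho+1)L$. Move the particle to one of them, obtaining $I'$. The other rapidities solve the $(N-1)$-particle equations with quantum numbers $I_k-\phi(\lambda_k-\lambda_a)/2\pi$, and these change by at most one. By the row sums of $G^{-1}$, each of those rapidities moves by at most $2\pi/L$. On $\Omega$ this changes their contribution to $Q_w$ by $O(1)$. Hence $p(I)\le Ce^{-w_*(2\pi s/L)}p(I')$. Summing over $I$ and $s'$ gives
$$\mathbb P(\Omega,\ s\text{ occupied})\le Ce^{-w_*(2\pi s/L)}. \tag{5.3}$$
Every moment of $\rho_I$ therefore has bounded expectation on $\Omega$.

Next we identify the limit. Along a subsequence, $\rho_I$ converges in law to a random measure $\sigma$ of mass $\varrho_0$. By Skorokhod's theorem we may suppose that $\rho_I\to\sigma$ almost surely. Then $(2\pi/L)\sum_j\delta_{y_j}$ tends to a measure $\nu(y)dy$ with $0\le\nu\le1$, and $2\pi\sigma=(\nu\circ\xi_\sigma)\,d_\sigma\,d\lambda$.

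If $I'$ arises from $I$ by a move from $y$ to $y'$, the expression $p(I)/(1+e^{Q_w(I')-Q_w(I)})$ is symmetric in $I$ and $I'$. Multiply this identity by a bounded continuous function of $\rho_I$, and by $L^{-2}$ times a test function of $(y,y')$. Sum over all states and moves, and pass to the limit using (5.2). With $e$ a primitive of $V_\sigma^w$, we get, almost surely and almost everywhere,
$$\nu(y)e^{e(y)}\big(1-\nu(y')\big)=\nu(y')e^{e(y')}\big(1-\nu(y)\big).$$
Since $0<\int\nu<\infty$, the ratio $\nu e^e/(1-\nu)$ is a finite positive constant.

Thus $\nu\circ\xi_\sigma=\vartheta=1/(1+e^\varepsilon)$, where $\varepsilon'=d_\sigma v_\sigma^w$. By (1.7),
$$\varepsilon'=w'+K*(v_\sigma^w\sigma)=w'+\frac1{2\pi}K*(\vartheta\varepsilon').$$
The first form shows that $\varepsilon-w$ is bounded, and the second integrates to (1.6).

To see that the solution is unique, take two, with $\alpha_1\ge\alpha_2$. By the mean value theorem, $\delta=\varepsilon_2-\varepsilon_1$ satisfies
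$$\delta=\alpha_1-\alpha_2+\frac1{2\pi}K*(\tilde\vartheta\delta),\qquad 0<\tilde\vartheta\le\sup\tilde\vartheta<1.$$
As $\int K=2\pi$, the Neumann series gives $\delta=0$ if $\alpha_1=\alpha_2$, and $\delta>0$ otherwise. In the latter case $\vartheta_1>\vartheta_2$ and $d_1\ge d_2$, so the two masses would differ. Hence $\sigma=\rho\,d\lambda$ is deterministic.

By this and (5.3), the measure $\rho_I$ and all its moments converge in probability. We may therefore choose sets of *typical* states, of probability tending to one, along which $\rho_I\to\rho$. From now on we omit the subscript $\sigma=\rho$.

Finally let $\eta_s\in\{0,1\}$ be the occupation of site $s$. We claim that
$$\mathbb E\,\Big|\frac1L\sum_sF(2\pi s/L)\,\eta_s(1-\eta_{s+m})-\int F\,\nu(1-\nu)\,\frac{dy}{2\pi}\Big|\to0 . \tag{5.4}$$
The convergence is uniform for $0<|m|\le o(L)$, and for $F$ in a bounded equicontinuous family on a fixed interval, extended by zero.

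Fix a small $\delta>0$, and let $\bar\eta_s$ be the average of $\eta_{s''}$ over $0<s''-s\le\delta L$. Expand the mean square of $L^{-1}\sum_sF(2\pi s/L)\,\eta_s(\eta_{s+m}-\bar\eta_s)$ as a sum over $s,s'$. The terms with $|s-s'|\le3\delta L$ contribute $O(\delta)$. Each other term is an average over $s''$ of
$$\mathbb E\big[\eta_s(\eta_{s+m}-\eta_{s''})\,\eta_{s'}(\eta_{s'+m}-\bar\eta_{s'})\big].$$
Exchanging the occupations of $s+m$ and $s''$ reverses the sign of the integrand. By (5.2), it changes $p$ by a factor $1+O(\delta)$ whenever either state is typical. So the expectation is $O(\delta)+o(1)$.

We may thus replace $\eta_{s+m}$ by $\bar\eta_s$, which converges to a local average of the continuous function $\nu$. Letting $\delta\to0$ proves (5.4).

## VI. PASSAGE TO THE EULER SCALE

Identify $\psi_I$ with the Slater determinant of $N$ lattice fermions at the sites $I_j$. We shall approximate a field $\Phi=\sum_i\Phi(g_i,f_i)$ by a one-body operator. Put $\kappa_m=\ell k_m$, and let
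$$\hat a(\kappa,y)=d\big(\xi^{-1}(y)\big)\sum_i\hat g_i(\kappa)\,e^{i\kappa V^{f_i}(y)}$$
be the Fourier transform in $x$ of its symbol.

Fix a large $A$, and define a matrix $\mathsf y$ by
$$\mathsf y(s+m,s)=\frac{\sqrt\ell}L\,\hat a(\kappa_m,y),\qquad y=\frac{\pi(2s+m)}L, \tag{6.1}$$
when $1/A\le|\kappa_m|\le A$ and $|y|\le A$. All other entries are zero. This matrix is Hermitian, of finite rank and with zero diagonal. For fixed $A$,
$$\|\mathsf y\|=O(\ell^{-1/2}),\qquad\|\mathsf y\|_2=O(1). \tag{6.2}$$
Let $Y$ be its second quantisation. We claim that
$$\lim_{A\to\infty}\limsup_{L\to\infty}\|(\Phi-Y)\omega^{1/2}\|_2=0 . \tag{6.3}$$

The square of this norm is $\mathbb E\|(\Phi-Y)\psi_I\|^2$. In (1.9) different values of $m$ give orthogonal vectors, and $|\hat g_i(\kappa_m)|\le CL/\ell|m|$. By (1.5), replacing $n_m$ by $B_m$ therefore produces an error whose squared norm is at most $C\sqrt L\log^2L/\ell$. This tends to zero by (1.8).

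What remains is a sum of the orthonormal vectors $\psi_{I+me_b}$, where $b$ labels the particle moved and $I_b+m$ is vacant. The coefficients are
$$\frac{\sqrt\ell}L\,d_b\sum_i\hat g_i(\kappa_m)\,e^{i\ell\Delta Q_{f_i}}. \tag{6.4}$$
We estimate the squared norm in four regions.

1. The terms with $|\kappa_m|>A$ contribute at most $C/A$, in every state.

2. For $|\kappa_m|<1/A$ we use the boundedness of $\sum_i\hat g_i$. The sum in (6.4) is then at most $C+C\sum_i|\Delta Q_{f_i}/k_m|$. By (5.1) and the bound on $v_\sigma^f$, the sum of its squares over $b$ is at most $CL$ times a moment $\int(1+|\lambda|)^{p}d\rho_I$. There are at most $L/A\ell$ values of $m$, so (5.3) bounds the expected contribution on $\Omega$ by $C/A$. Off $\Omega$ the trivial bound $CL/\ell$ suffices.

3. Take $1/A\le|\kappa_m|\le A$ and a midpoint $|y|>A$. These terms contribute at most $CA/L$ times the number of particles with $|y_b|>A-1$. Its expectation tends to zero in the double limit, by (5.3).

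4. In the remaining region, (5.2) shows that (6.4) differs from (6.1) by $o(\sqrt\ell/L)$, uniformly in typical states. There are $O(L^2/\ell)$ terms. The contribution is therefore $o(1)$ in typical states, and it is $O(1)$ in all states.

This proves (6.3).

Now take several fields, and let $\Pi$ be the projection onto the occupied sites of $I$. We have
$$\langle\psi_I,Y_iY_j\psi_I\rangle=c_{ij}(I),\qquad c_{ij}(I)=\operatorname{tr}\Pi\,\mathsf y_i(1-\Pi)\,\mathsf y_j=\frac\ell{L^2}\sum_{m,s}\eta_s(1-\eta_{s+m})\,\overline{\hat a_i}\,\hat a_j ,$$
where the sum has the cut-offs of (6.1). Apply (5.4) to the sum over $s$. The sum over $m$ is a Riemann sum of mesh $2\pi\ell/L$. Hence $c_{ij}(I)$, which is bounded, converges in probability to
$$\mathcal C^A_{ij}=\int_{1/A\le|\kappa|\le A}\frac{d\kappa}{2\pi}\int_{|y|\le A}\frac{dy}{2\pi}\,\nu(1-\nu)\,\overline{\hat a_i}\,\hat a_j . \tag{6.5}$$
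This is real and symmetric in $i,j$. Since $\nu\,dy/2\pi=\rho\,d\lambda$, Plancherel's theorem gives $\mathcal C_{ij}^A\to\mathcal C_{ij}$ as $A\to\infty$. Together with (6.3), this proves (1.10).

For (1.11) we use the fact that $Y$ almost commutes with the state. We have
$$\|[Y,\omega^{1/2}]\|_2^2=\sum_{I,J}|Y_{JI}|^2\big(\sqrt{p(I)}-\sqrt{p(J)}\big)^2,\qquad\sum_J|Y_{JI}|^2\le\|\mathsf y\|_2^2 .$$
If $Y_{JI}\ne0$ and either state is typical, then $p(J)/p(I)=1+o(1)$ by (5.2). So the commutator tends to zero. Duhamel's formula gives
$$\|e^{i\Phi}\omega^{1/2}-\omega^{1/2}e^{iY}\|_2\le\|\Phi\,\omega^{1/2}-\omega^{1/2}Y\|_2 .$$
Apply this to one factor at a time, and take the scalar product with $\omega^{1/2}$. In the double limit (6.3), the left side of (1.11) may then be replaced by
$$\langle e^{iY_1}\cdots e^{iY_r}\rangle=\mathbb E\det\big(1+\Pi(U-1)\Pi\big),\qquad U=e^{i\mathsf y_1}\cdots e^{i\mathsf y_r}.$$

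Expand the logarithm of the determinant in the $\mathsf y_i$. The first-order terms vanish, since the diagonals are zero. By (6.2), the terms of order three and higher total $O(\ell^{-1/2})$. Therefore
$$\log\det\big(1+\Pi(U-1)\Pi\big)=-\frac12\sum_ic_{ii}(I)-\sum_{i<j}c_{ij}(I)+O(\ell^{-1/2}).$$
Use (6.5), and let $A\to\infty$. This proves (1.11).

## VII. CONCLUSIONS

We have shown that single particle–hole pairs carry the whole Euler-scale spectral weight of the density in the repulsive Bose gas, at any coupling. Commutation with the higher conservation laws [13] reduces the other densities and currents to this one operator. A sum rule, valid in each eigenstate, takes the place of any assumption of local equilibrium. The outcome is the Gaussian theory of linearised generalised hydrodynamics, with the coefficients predicted in ref. [3].

Two limitations should be stated. First, $L$ and $\ell$ tend to infinity together, subject to (1.8). The ring is much longer than the distance travelled by a typical excitation, but we have not treated the order of limits in which $L\to\infty$ comes first. Second, the higher densities and the Drude matrix in (2.3) and (2.4) are defined with an average over a small fluid cell, and the Drude matrix is taken at small non-zero wave number. No such average enters (1.12) or (2.5).

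The estimate (3.4) ceases to be informative when $m$ approaches $\sqrt L$. We expect further particle–hole pairs to become important there, and to produce the diffusive broadening predicted in ref. [22]. That question remains open.
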